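\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\area}{area}

\title{Min-max widths and Newton polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The widths $\omega_1\le\omega_2\le\cdots$ of a Riemannian surface are Gromov's nonlinear analogue, for the length functional, of the eigenvalues of the Laplacian. We compute all the widths of every flat torus and, more generally, of every compact flat $2$-orbifold $M$. This includes Klein bottles, rectangles and the equilateral triangle.

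The answer is a lattice isoperimetric problem: $\omega_p(M)$ is half the area of $M$ times the least perimeter of a polygon of frequencies that carries $p+1$ linearly independent trigonometric polynomials on $M$. For the lower bound we attach Newton polygons and leading coefficients to the curves of an arbitrary sweepout.

As a consequence, if $M$ has area $A$ and its boundary has length $\ell$, then $\omega_p(M)=\sqrt{\pi Ap}-\ell/4+o(1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a discrete group of isometries of $\R^2$ with compact quotient $M=\R^2/\Gamma$. These quotients, the compact \emph{flat $2$-orbifolds}, come in seventeen types: tori, Klein bottles, cylinders, M\"obius bands, rectangles, three kinds of triangles, and nine types with cone points, such as the surface of a regular tetrahedron. We write $A$ for the area of $M$ and $\ell$ for the length of its boundary. The translations in $\Gamma$ form a lattice $\Lambda$, and the finite group $H=\Gamma/\Lambda$ acts on the torus $T=\R^2/\Lambda$ with quotient $M$. In particular $\area(T)=|H|A$. A reader who is interested only in tori can take $H$ to be trivial.

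\subsection*{Sweepouts and widths}

Let $\CC$ be the space of $H$-invariant sets of finite perimeter in $T$, modulo null sets and with the $L^1$ topology. Complementation is a free involution of $\CC$. The quotient $\ZZ$ is the space of mod $2$ boundaries in $M$, relative to $\partial M$, with the flat topology. The element $\partial E\in\ZZ$ defined by $E\in\CC$ has \emph{mass}
\[
\mass(\partial E)=\per(E)/|H|,
\]
which is its length in the interior of $M$. Let $\lambda\in H^1(\ZZ;\Z_2)$ be the class of the double cover $\CC\to\ZZ$. The following is the standard definition \cite{Gro,Guth,MN,LMN}.

\begin{definition}
A \emph{$p$-sweepout} is a continuous map $\Phi:X\to\ZZ$ from a finite simplicial complex, such that $\Phi^*\lambda^p\neq0$ and with \emph{no concentration of mass}: the mass of $\Phi(x)$ in a disc of radius $r$ tends to zero with $r$, uniformly in $x$ and in the disc. The \emph{$p$-width} of $M$ is
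\[
\omega_p(M)=\inf_{\Phi}\ \sup_{x\in X}\ \mass(\Phi(x)),
\]
where $\Phi$ ranges over all $p$-sweepouts.
\end{definition}

The sequence of widths is also called the \emph{volume spectrum}, and it is defined in the same way for every compact Riemannian manifold. Its order of growth was found by Gromov \cite{Gro} and Guth \cite{Guth}, and Liokumovich, Marques and Neves \cite{LMN} proved that it obeys a Weyl law.

Exact values are much harder to obtain. Chodosh and Mantoulidis \cite{CM} used the sine-Gordon equation to show that each width of a closed surface is a sum of lengths of closed geodesics. They deduced that the round sphere has $\omega_p=2\pi\lfloor\sqrt p\rfloor$, and hence that the constant in the Weyl law for surfaces is $\sqrt\pi$. Marx-Kuo \cite{MK} did the corresponding computation for the round projective plane. For flat surfaces, the closest work that we know is by Chodosh and Cholsaipant \cite{CC}, who found the first four widths of the equilateral triangle and the first three of the square.

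The computation for the sphere depends on the scarcity of short closed geodesics on a nearly round ellipsoid, which allows the widths to be identified by counting. A torus has closed geodesics in every homotopy class, so that this argument leaves open the next natural case:

\begin{problem}
\label{prob:main}
Compute $\omega_p$, for all $p$, for the flat tori. Do the same for the square and the equilateral triangle.
\end{problem}

\subsection*{Trigonometric polynomials and lattice polygons}

Let $\Lambda^*$ be the dual lattice of $\Lambda$. A \emph{trigonometric polynomial} is a finite sum
\[
f(y)=\sum_{v\in\Lambda^*}a_v\,e^{2\pi i\ip vy},
\]
and its \emph{Newton polygon} is the convex hull of the $v$ with $a_v\ne0$. We count points and segments as polygons, and the perimeter of a segment is twice its length.

\begin{definition}
A convex polygon $K$ is \emph{admissible} if its vertices lie in $\Lambda^*$, it equals $-K$, and it is invariant under the linear parts of the elements of $\Gamma$. We denote by $\PP(K)$ the space of real $\Gamma$-invariant trigonometric polynomials with Newton polygon contained in $K$, and we put
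\[
N(K)=\dim\PP(K),\qquad c(K)=\frac A2\,\per(K).
\]
\end{definition}

If $M$ is a torus then $N(K)$ is the number of points of $\Lambda^*$ in $K$. If $M$ is a rectangle or a triangle, it is the number of orbits of such points under the linear parts of $\Gamma$.

\subsection*{This paper}

We solve Problem~\ref{prob:main}, for all seventeen types at once. To our knowledge the full volume spectrum had not been computed for any of them.

\begin{theorem}[Proposition~\ref{prop:upper} and Corollary~\ref{cor:lower}]
\label{thm:main}
For every compact flat $2$-orbifold $M$ and every $p\ge1$,
\[
\omega_p(M)=\min\{c(K): K\text{ admissible},\ N(K)\ge p+1\}.
\]
\end{theorem}

The minimum exists because only finitely many admissible polygons have perimeter below a given bound. For the same reason, the theorem computes each width in finitely many steps. In the case of a torus it can be restated without polygons:

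\begin{corollary}[Section~\ref{sec:examples}]
\label{cor:torus}
For a flat torus $\R^2/\Lambda$, the width $\omega_p$ is the minimum of $|w_1|+\dots+|w_m|$ over all lists of primitive vectors $w_1,\dots,w_m\in\Lambda$, repetitions allowed, such that
\[
w_1+\dots+w_m\in2\Lambda
\qquad\text{and}\qquad
m+\frac1A\sum_{i<j}|\det(w_i,w_j)|\ \ge\ p.
\]
In particular, $\omega_{2j-1}=\omega_{2j}$ for all $j\ge1$.
\end{corollary}

In words, $\omega_p$ is the least length of a family of simple closed geodesics, in general position and null-homologous mod $2$, in which the number of geodesics plus the number of crossings is at least $p$.

The formula is precise enough to give a second term in the Weyl law:

\begin{theorem}[Section~\ref{sec:weyl}]
\label{thm:weyl}
For every compact flat $2$-orbifold, as $p\to\infty$,
\[
\omega_p(M)=\sqrt{\pi Ap}-\frac\ell4+o(1).
\]
\end{theorem}

The first term gives a new proof, with no differential equations, that the constant in the Weyl law is $\sqrt\pi$.

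In Section~\ref{sec:upper} we prove the upper bound in Theorem~\ref{thm:main}. We sweep out $M$ by the zero sets of the functions in $\PP(K)$ and estimate their lengths by Crofton's formula, as is done for ordinary polynomials in \cite{Guth,CM}.

Section~\ref{sec:lower} contains the lower bound. We record a curve by the signs that it induces on the vertices of a graph in $T$, and we associate a polygon to such a vector of signs. Polygons of this kind are well known; see Remark~\ref{rem:credit}. The main step is to show that each vertex of the polygon also carries a \emph{phase}, which behaves like the argument of the corresponding coefficient of a trigonometric polynomial. With these phases we turn an arbitrary sweepout into an odd family of nonzero trigonometric polynomials with short Newton polygons, and then we count dimensions (Theorem~\ref{thm:discrete}).

Section~\ref{sec:explicit} has examples and the proof of Theorem~\ref{thm:weyl}. Besides textbook facts, the only result that we take from elsewhere is the approximation theorem quoted as Theorem~\ref{thm:LMN}.

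\section{The zero sets of trigonometric polynomials}
\label{sec:upper}

\subsection{Slicing by closed geodesics}

For a primitive vector $w\in\Lambda$, the closed geodesics with direction $w$ foliate $T$. We give the set of them its translation-invariant probability measure, and speak of a \emph{random $w$-geodesic}.

If $E\subset T$ has finite perimeter, we write $\partial^*E$ for its reduced boundary and $\nu$ for the inner unit normal. At each point of $\partial^*E$ the blow-ups of $E$ converge to the half-plane with inner normal $\nu$. We use the following standard facts \cite[Theorems 3.59, 3.61, 3.103 and 3.108]{AFP}.

\begin{lemma}
\label{lem:slice}
Let $E\subset T$ be measurable, and let $\gamma$ be a random $w$-geodesic.
\begin{enumerate}
\item If the expected number of boundary points of $E\cap\gamma$ in $\gamma$ is finite for two linearly independent choices of $w$, then $E$ has finite perimeter.
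\item If $E$ has finite perimeter, then almost surely the set $\gamma\cap\partial^*E$ is finite and $E$ has density $0$ or $1$ at every other point of $\gamma$. This density is constant on each component of $\gamma\setminus\partial^*E$, and it changes across each point of $\gamma\cap\partial^*E$.
\item If $E$ has finite perimeter and $U\subset T$ is a Borel set, the expected number of points in $\gamma\cap\partial^*E\cap U$ is
\[
\frac1{\area(T)}\int_{\partial^*E\cap U}|\ip\nu w|.
\]
\end{enumerate}
\end{lemma}

We write $h_K(u)=\max_{v\in K}\ip vu$ for the support function of a convex set $K$. The following two identities will be used together, with $\nu$ a unit vector:
\begin{equation}
\label{eq:cauchy}
\int_{S^1}h_K(u)\,du=\per(K),\qquad
\int_{S^1}|\ip\nu u|\,du=4.
\end{equation}

\subsection{Trigonometric sweepouts}

\begin{proposition}
\label{prop:upper}
If $K$ is admissible and $N(K)\ge p+1$, then $\omega_p(M)\le c(K)$.
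\end{proposition}

\begin{proof}
Let $f\in\PP(K)$ be nonzero and put $E=\{f>0\}$. On a $w$-geodesic, $f$ restricts to a trigonometric polynomial in one variable, of degree at most $h_K(w)$. The restriction vanishes identically or has at most $2h_K(w)$ zeros, so the slice of $E$ has at most $2h_K(w)$ boundary points. By Lemma~\ref{lem:slice}, $E$ has finite perimeter and
\[
\int_{\partial^*E}|\ip\nu w|\le2\area(T)\,h_K(w).
\]
This extends to all $w\in\R^2$ by homogeneity and continuity. Integrating over $S^1$ and using \eqref{eq:cauchy} gives $4\per(E)\le2\area(T)\per(K)$, which says that $\mass(\partial E)\le c(K)$.

A random $w$-geodesic meets a given disc of radius $r$ with probability $O(r)$. Thus the same argument, applied to a basis of $\Lambda$, bounds the mass in that disc by $O(r)$, uniformly in $f$ and in the disc.

The zero set of $f$ is a null set. Hence $f\mapsto\{f>0\}$ is a continuous map from $\PP(K)\setminus\{0\}$ to $\CC$, and it takes opposite functions to complementary sets. On the unit sphere of a $(p+1)$-dimensional subspace it induces a map $\R P^p\to\ZZ$ that pulls back $\lambda$ to the generator of $H^1(\R P^p;\Z_2)$. This map is a $p$-sweepout.
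\end{proof}

\section{The Newton polygons of a sweepout}
\label{sec:lower}

\subsection{Sign vectors and height functions}

Let $G$ be a finite graph embedded in $T$ and preserved by $H$. Loops and multiple edges are allowed. A \emph{sign vector} is an $H$-invariant function $s$ from the vertices of $G$ to $\{-1,0,1\}$. We denote by $G_s$ the subgraph induced by the vertices where $s\neq0$, and we write $s'\preceq s$ if $s'$ is obtained from $s$ by changing some entries to zero.

For a directed edge $e$ of $G_s$, let $n(e)$ be $1$ if its ends have different signs and $0$ otherwise. Let $\delta(e)\in\R^2$ be its \emph{displacement}, the vector from the tail to the head of any lift of $e$ to $\R^2$. We extend $n$ and $\delta$ additively to walks. If $\gamma$ is a closed walk then $n(\gamma)$ is even, and $\delta(\gamma)\in\Lambda$ is the homology class of $\gamma$.

\begin{definition}
A sign vector $s$ is \emph{filling} if $G_s$ has two closed walks with linearly independent displacements. In that case, the \emph{Newton polygon} of $s$ is
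\[
K(s)=\{v\in\R^2:\ 2\ip v{\delta(\gamma)}\le n(\gamma)\text{ for every closed walk $\gamma$ in }G_s\}.
\]
\end{definition}

Every closed walk splits into directed cycles, so finitely many of these inequalities suffice. The set $K(s)$ contains $0$. It is centrally symmetric because walks can be reversed, and it is invariant under the linear parts of $\Gamma$ because $s$ is $H$-invariant. It is bounded because $s$ is filling. Finally, for filling sign vectors,
\begin{equation}
\label{eq:monotone}
K(-s)=K(s),\qquad\text{and}\qquad s'\preceq s\ \Longrightarrow\ K(s)\subset K(s').
\end{equation}

\begin{example}
Let $M=\R^2/\Z^2$ and $f=\cos(2\pi y_1)\cos(2\pi y_2)$. Let $G$ be a fine square grid with no vertex on the zero set of $f$, and let $s$ be the sign of $f$. A closed walk with displacement $(a,b)$ has at least $2|a|+2|b|$ changes of sign, with equality for the rows and columns of the grid. So $K(s)=[-1,1]^2$, which is the Newton polygon of $f$.
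\end{example}

Fix a filling sign vector $s$ and a vertex $v$ of the polygon $K(s)$. Define the \emph{slack} of a walk $\gamma$ in $G_s$ as $n(\gamma)-2\ip v{\delta(\gamma)}$. Closed walks have nonnegative slack, and we call those of slack zero \emph{tight}. A directed edge is \emph{tight} if it belongs to a tight closed walk. The connected components of the digraph of tight edges are strongly connected.

\begin{lemma}
\label{lem:core}
\ 
\begin{enumerate}
\item Every closed walk that consists of tight edges is tight.
\item Exactly one component of the digraph of tight edges contains a tight closed walk with nonzero displacement. We denote it by $C_v(s)$.
\item The preimage $\widetilde C_v(s)$ of $C_v(s)$ in $\R^2$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_1\cdots e_k$ be a closed walk of tight edges. For each $i$ there is a walk $\rho_i$ such that $e_i\rho_i$ is a tight closed walk. The closed walks $e_1\cdots e_k$ and $\rho_k\cdots\rho_1$ have nonnegative slacks with sum zero. This proves (1).

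Since $v$ is a vertex of $K(s)$, the normals of the inequalities that are active at $v$ span $\R^2$. (This is also true if $K(s)$ is a point or a segment.) So there are tight closed walks $\gamma_1$ and $\gamma_2$ with independent displacements. Two closed curves in a torus with independent homology classes must meet, and $G$ is embedded, so $\gamma_1$ and $\gamma_2$ share a vertex. For the same reason, every closed walk with nonzero displacement shares a vertex with $\gamma_1$ or with $\gamma_2$. This proves (2).

Each component of $\widetilde C_v(s)$ covers $C_v(s)$, so it contains a bi-infinite lift of $\gamma_1$ and one of $\gamma_2$. Every such lift of $\gamma_1$ meets every such lift of $\gamma_2$, because they follow two non-parallel lines at bounded distance. Hence there is only one component.
\end{proof}

\begin{definition}
A \emph{height function} for $(s,v)$ is an integer-valued function $\theta$ on the vertices of $\widetilde C_v(s)$ such that $(-1)^\theta=s$ and such that $\theta$ increases by $n(e)$ along every lift of every tight edge $e$ of $C_v(s)$.
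\end{definition}

\begin{proposition}
\label{prop:height}
A height function $\theta$ for $(s,v)$ exists, and it is unique up to adding an even integer. The function
\begin{equation}
\label{eq:periodic}
\varphi(y)=\theta(y)-2\ip vy
\end{equation}
is $\Lambda$-periodic. Moreover $v\in\Lambda^*$, so that $K(s)$ is admissible.
\end{proposition}

\begin{proof}
The digraph $C_v(s)$ is strongly connected and all its closed walks have slack zero. So there is a real function $\varphi$ on its vertices that increases along each tight edge $e$ by $n(e)-2\ip v{\delta(e)}$. Then $\theta(y)=\varphi(y)+2\ip vy$ increases by $n(e)$ along the lifts of $e$. Add a constant so that, at one vertex, $\theta$ is an integer with $(-1)^\theta=s$. By Lemma~\ref{lem:core}(3) the same then holds at every vertex, and $\theta$ is unique up to an even constant.

For $w\in\Lambda$, the vertices $y$ and $y+w$ have the same sign. Thus $2\ip vw=\theta(y+w)-\theta(y)$ is an even integer, which means that $v\in\Lambda^*$.
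\end{proof}

\begin{remark}
\label{rem:credit}
Polygons defined by intersection numbers with closed curves, and the integrality of their vertices, go back to Thurston \cite{Thu} and, for graphs on the torus, to Schrijver \cite{Sch}. Cossarini and Dehornoy \cite{CD} describe their lattice points by coorientations of curve systems, which amount to height functions. Height functions whose slope is a vertex of a Newton polygon are also familiar from the dimer model \cite{KOS}. What we use here is that such a function determines the periodic part \eqref{eq:periodic} modulo~$2$, and that replacing $s$ by $-s$ adds $1$ to it.
\end{remark}

\subsection{From families of sign vectors to trigonometric polynomials}

\begin{lemma}
\label{lem:phase}
Consider a chain $s_0\succeq\dots\succeq s_r$ of filling sign vectors, all with the same Newton polygon $K$, together with weights $t_0,\dots,t_r\ge0$ of sum $1$. To these data one can assign a function $f\in\PP(K)$ in such a way that:
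\begin{enumerate}
\item The coefficients of $f$ have modulus $1$ at the vertices of $K$ and are zero elsewhere.
\item The function $f$ depends continuously on the weights, and it does not change if a term of weight zero is deleted from the chain.
\item Replacing every $s_j$ by $-s_j$ replaces $f$ by $-f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be a vertex of $K$. A closed walk that is tight for $s_j$ is tight for $s_0$, so $C_v(s_j)\subset C_v(s_0)$. Choose a height function $\theta_v$ for $(s_0,v)$. It restricts to a height function for each $(s_j,v)$. Let $\varphi_v$ be its periodic part \eqref{eq:periodic}, and let $m_{v,j}$ be the mean of $\varphi_v$ over the vertices of $C_v(s_j)$. Put
\[
f_v(y)=\exp\Big(\pi i\Big(2\ip vy+\sum_jt_j\,m_{v,j}\Big)\Big),
\qquad
f=\sum_{v\text{ vertex of }K}f_v.
\]
Another choice of $\theta_v$ adds one and the same even integer to all the $m_{v,j}$, and so it gives the same $f_v$. This proves (1) and (2). Part (3) holds because $\theta_v+1$ is a height function for $(-s_0,v)$.

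It remains to show that $f$ is real and $\Gamma$-invariant. The tight walks for $-v$ are the reverses of those for $v$, and $-\theta_v$ is a height function for $(s_0,-v)$. Hence $f_{-v}=\overline{f_v}$, and $f$ is real.

Now let $g(y)=Py+b$ be an element of $\Gamma$, and put $v'=P^{\mathsf T}v$. Then $C_{v'}(s_j)=g^{-1}C_v(s_j)$, and $\theta_v\circ g$ is a height function for $(s_0,v')$. Its periodic part is $\varphi_v\circ g+2\ip vb$. Thus we may take $m_{v',j}=m_{v,j}+2\ip vb$, which gives $f_{v'}=f_v\circ g$. Summing over $v$ we obtain $f\circ g=f$.
\end{proof}

\begin{definition}
\label{def:family}
A \emph{discrete $p$-sweepout} on $G$ consists of a finite simplicial complex $Y$ with a free simplicial involution $x\mapsto-x$, and of a sign vector $s_x$ for each vertex $x$ of $Y$, such that:
\begin{itemize}
\item The class of the double cover $Y\to Y/\pm$ has nonzero $p$-th power.
\item $s_{-x}=-s_x$ for all $x$.
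\item For each simplex $\sigma$ of $Y$, the following sign vector $s_\sigma$ is filling. At a vertex of $G$ where all the $s_x$ with $x\in\sigma$ agree, $s_\sigma$ is their common value. Elsewhere it is zero.
\end{itemize}
\end{definition}

\begin{theorem}
\label{thm:discrete}
Every discrete $p$-sweepout has a simplex $\sigma$ with $N(K(s_\sigma))\ge p+1$.
\end{theorem}

\begin{proof}
A point of $Y$ can be written as $\sum_jt_j\hat\sigma_j$, where $\sigma_0\subset\dots\subset\sigma_r$ is a chain of simplices, $\hat\sigma_j$ is the barycenter of $\sigma_j$, and the weights $t_j\ge0$ have sum $1$. Then $s_{\sigma_0}\succeq\dots\succeq s_{\sigma_r}$, and by \eqref{eq:monotone} the polygons $K_j=K(s_{\sigma_j})$ satisfy $K_0\subset\dots\subset K_r$.

For each polygon $K$, let $\tau_K$ be the sum of the $t_j$ with $K_j=K$. If $\tau_K>0$, let $f^K$ be the function that Lemma~\ref{lem:phase} assigns to the subchain of those $s_{\sigma_j}$ with $K_j=K$, with weights $t_j/\tau_K$. Define
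\[
F\Big(\sum_jt_j\hat\sigma_j\Big)=\sum_{K:\ \tau_K>0}\tau_K\,f^K.
\]
The functions $f^K$ are bounded by part (1) of the lemma. Together with part (2), this shows that $F$ is well defined and continuous. By part (3) it is odd. Its value at the point above lies in $\PP(K_r)$.

The map $F$ never vanishes. Indeed, the polygons with $\tau_K>0$ are nested, so the largest of them has a vertex that lies in none of the others. The coefficient of $F$ at that vertex is nonzero.

Suppose now that $N(K(s_\sigma))\le p$ for all $\sigma$. Then the image of $F$ is contained in a finite union of linear spaces of dimension at most $p$. A generic linear map from their sum to $\R^p$ is injective on each of them. Composing $F$ with it and normalizing, we get an odd map $Y\to S^{p-1}$. So the class of the double cover $Y\to Y/\pm$ is pulled back from $\R P^{p-1}$, and its $p$-th power is zero. This is a contradiction.
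\end{proof}

To apply this theorem we have to discretize an arbitrary sweepout. The next lemma does so, and it is proved in Section~\ref{sec:proof}.

\begin{lemma}
\label{lem:discretize}
Let $L'>\omega_p(M)$. Then there are a graph $G$ and a discrete $p$-sweepout on $G$ such that $c(K(s_\sigma))\le L'$ for every simplex $\sigma$.
\end{lemma}

\begin{corollary}
\label{cor:lower}
There is an admissible polygon $K$ with $N(K)\ge p+1$ and $c(K)\le\omega_p(M)$.
\end{corollary}

\begin{proof}
For every $L'>\omega_p(M)$, Lemma~\ref{lem:discretize}, Theorem~\ref{thm:discrete} and Proposition~\ref{prop:height} give an admissible $K$ with $N(K)\ge p+1$ and $c(K)\le L'$. Since there are finitely many admissible polygons of bounded perimeter, one polygon works for all $L'$.
\end{proof}

Together with Proposition~\ref{prop:upper}, this proves Theorem~\ref{thm:main}.

\subsection{Proof of Lemma~\ref{lem:discretize}}
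\label{sec:proof}

We need neighboring curves of the sweepout to coincide except along a set of small length. This is provided by the approximation theorem of Liokumovich, Marques and Neves, which extends the closed case treated in \cite{MN}. We state it for surfaces. Sweepouts of a surface $R$ are defined as above, with sets of finite perimeter in $R$ and their perimeter in the interior of $R$. The \emph{mass distance} between $\partial E$ and $\partial E'$ is the perimeter of the symmetric difference $E\triangle E'$ in the interior of $R$.

\begin{theorem}[{\cite[Section 2]{LMN}}]
\label{thm:LMN}
Let $R$ be a compact Riemannian surface with Lipschitz (possibly empty) boundary. Suppose that $R$ has a $p$-sweepout, with no concentration of mass, in which all masses are at most $L$. Then, for each $\eta>0$, it has a $p$-sweepout that is continuous for the mass distance and in which all masses are at most $L+\eta$.
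\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:discretize}]
Take a $p$-sweepout of $M$ with all masses at most $L$, where $L<L'$. Fix $\eta\in(0,1)$ so small that
\begin{equation}
\label{eq:eta}
\frac{(1+\pi\eta/2)(L+\eta)}{(1-\eta)\cos\eta}\le L'.
\end{equation}
Choose a finite set $W$ of primitive vectors of $\Lambda$ whose directions cut $S^1$ into arcs of length at most $\eta$.

\smallskip
\emph{Step 1: The complex $Y$.}
Let $B\subset T$ be the union of the closed discs of radius $r$ around the finitely many points that are fixed by a nontrivial rotation in $H$. For small $r$, the space $R=\overline{(T\setminus B)}/H$ is a flat surface with piecewise smooth boundary and no cone points. We also take $r$ so small that, for each $w\in W$, a random $w$-geodesic meets $B$ with probability less than $\eta/2$.

The map $E\mapsto E\setminus B$ is continuous, commutes with complementation, and does not increase the relative perimeter in any open set. It therefore turns our sweepout into a $p$-sweepout of $R$, to which we apply Theorem~\ref{thm:LMN}. Let $Y$ be the induced double cover of the new parameter space, with deck transformation $x\mapsto-x$. The class of this cover has nonzero $p$-th power. For $x\in Y$ we obtain $H$-invariant sets $E_x\subset T\setminus B$ of finite perimeter such that $E_{-x}$ is the complement of $E_x$ in $T\setminus B$ and
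\[
\per(E_x;T\setminus B)\le|H|(L+\eta).
\]
These sets depend continuously on $x$ for the metric $\area(E\triangle E')+\per(E\triangle E';T\setminus B)$.

By uniform continuity we can triangulate $Y$ equivariantly, and so finely that for every simplex $\sigma$, every vertex $x_0\in\sigma$ and every $w\in W$,
\begin{equation}
\label{eq:fine}
\sum_{x\in\sigma}\Big(\area(E_x\triangle E_{x_0})+|w|\per(E_x\triangle E_{x_0};T\setminus B)\Big)<\frac\eta2\area(T).
\end{equation}
Here and below, $x$ ranges over vertices.

\smallskip
\emph{Step 2: The signs.}
We first fix a rule for breaking ties on boundaries. Choose an $H$-invariant function $\chi$ from the unit tangent bundle of $T$ to $\{-1,0,1\}$ such that $\chi(y,-\nu)=-\chi(y,\nu)$, and such that $\chi(y,\nu)=0$ only if some element of $H$ takes $(y,\nu)$ to $(y,-\nu)$. No regularity is required of $\chi$, so it can be chosen one orbit at a time.

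For a vertex $x$ of $Y$ and a point $y\in T\setminus B$, put
\[
s_x(y)=
\begin{cases}
1&\text{if $E_x$ has density $1$ at $y$,}\\
-1&\text{if $E_x$ has density $0$ at $y$,}\\
\chi(y,\nu)&\text{if $E_x$ blows up at $y$ to the half-plane with inner normal $\nu$,}\\
0&\text{otherwise.}
\end{cases}
\]
On $B$ put $s_x=0$. Then $s_x$ is $H$-invariant and $s_{-x}=-s_x$. In the third case the stabilizer of $y$ preserves the half-plane, so $s_x(y)\neq0$. Note also that $s_x(y)=s_{x'}(y)$ whenever $E_x\triangle E_{x'}$ has density $0$ at $y$.

\smallskip
\emph{Step 3: The graph $G$.}
Fix a simplex $\sigma$ and a vertex $x_0$ of it. For $u\in\R^2$ define
\[
z(u)=\frac1{2\area(T)}\int_{\partial^*E_{x_0}\setminus B}|\ip\nu u|.
\]
Let $w\in W$. Call a $w$-geodesic \emph{good} if it avoids $B$ and if all the sets $E_x\triangle E_{x_0}$, for $x\in\sigma$, have density $0$ at all of its points.

By Lemma~\ref{lem:slice}(2), almost every $w$-geodesic that avoids $B$ and is not good either meets some $\partial^*(E_x\triangle E_{x_0})$ outside $B$, or consists of points of density $1$ of some $E_x\triangle E_{x_0}$. By Lemma~\ref{lem:slice}(3), Fubini's theorem and \eqref{eq:fine}, these events have total probability less than $\eta/2$. So a random $w$-geodesic is good with probability at least $1-\eta$.

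The expected number of its intersections with $\partial^*E_{x_0}\setminus B$ is $2z(w)$. Hence there is a good $w$-geodesic $\gamma_{\sigma,w}$ that satisfies the conclusions of Lemma~\ref{lem:slice}(2) for $E_{x_0}$ and meets $\partial^*E_{x_0}$ in at most $2z(w)/(1-\eta)$ points. Along $\gamma_{\sigma,w}$ all the functions $s_x$ with $x\in\sigma$ agree and are nowhere zero. Their common value changes exactly once at each point of $\partial^*E_{x_0}$, and nowhere else.

Let $G$ be the union of the geodesics $\gamma_{\sigma,w}$, for all $\sigma$ and $w$, and of their images under $H$. Its vertices are the points where two of these geodesics cross. We restrict each $s_x$ to the vertices of $G$. Then $\gamma_{\sigma,w}$ is a closed walk in $G_{s_\sigma}$ with displacement $w$ and with $n(\gamma_{\sigma,w})\le2z(w)/(1-\eta)$. Since $W$ spans $\R^2$, the sign vector $s_\sigma$ is filling. We thus have a discrete $p$-sweepout, and $K=K(s_\sigma)$ satisfies
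\begin{equation}
\label{eq:support}
h_K(w)\le\frac{z(w)}{1-\eta}\qquad\text{for all }w\in W.
\end{equation}

\smallskip
\emph{Step 4: The perimeter.}
The function $z$ is a seminorm with Lipschitz constant at most $(L+\eta)/(2A)$. By \eqref{eq:cauchy}, its integral over $S^1$ is at most $2(L+\eta)/A$.

Every unit vector $u$ can be written as $\alpha u_1+\beta u_2$ with $\alpha,\beta\ge0$, where $u_1$ and $u_2$ are unit vectors in directions of $W$, each making an angle of at most $\eta$ with $u$. Taking the scalar product with $u$ shows that $\alpha+\beta\le1/\cos\eta$. Since $h_K$ is sublinear, \eqref{eq:support} gives
\[
h_K(u)\le\frac1{(1-\eta)\cos\eta}\Big(z(u)+\frac{\eta(L+\eta)}{2A}\Big).
\]
Integrating over $S^1$ and multiplying by $A/2$, we find that $c(K)$ is at most the left-hand side of \eqref{eq:eta}.
\end{proof}

\section{Explicit widths; a two-term Weyl law}
\label{sec:explicit}

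\subsection{Tori, squares and triangles}
\label{sec:examples}

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
Cut the boundary of an admissible polygon $K$ into primitive lattice segments. They come in opposite pairs $\pm v_1,\dots,\pm v_m$, and $K$ is the Minkowski sum of the segments $[-v_i/2,v_i/2]$. Conversely, such a sum, with the $v_i$ primitive in $\Lambda^*$, has its vertices in $\Lambda^*$ exactly when $\sum v_i\in2\Lambda^*$. Its perimeter is $2\sum|v_i|$. The lattice $\Lambda^*$ has covolume $1/A$, so Pick's formula gives
\[
N(K)=1+m+A\sum_{i<j}|\det(v_i,v_j)|.
\]
Rotation by a right angle followed by multiplication by $A$ maps $\Lambda^*$ onto $\Lambda$. If $w_i$ is the image of $v_i$, then Theorem~\ref{thm:main} becomes the stated formula. The last claim holds because $N(K)$ is always odd.
\end{proof}

\begin{example}[The square torus]
For $\R^2/\Z^2$ the first ten widths are as follows.
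\[
\begin{array}{c|c|l}
p&\omega_p&w_1,\dots,w_m\\ \hline
1,2&2&(1,0),\ (1,0)\\
3,4&2\sqrt2&(1,1),\ (1,-1)\\
5,6&2+\sqrt2&(1,0),\ (0,1),\ (1,1)\\
7,8&4&(1,0),\ (1,0),\ (0,1),\ (0,1)\\
9,10&2+2\sqrt2&(1,0),\ (1,0),\ (1,1),\ (1,-1)
\end{array}
\]
\end{example}

\begin{remark}
Hutchings \cite{Hut} showed that the $p$-th ECH capacity of the unit disc cotangent bundle of $\R^2/\Z^2$ is the least perimeter of a convex lattice polygon with $p+1$ lattice points. By Theorem~\ref{thm:main}, $2\omega_p$ is given by the analogous minimum over the polygons that have at least $p+1$ lattice points and are symmetric about the origin.
\end{remark}

\begin{example}[The square]
For $M=[0,1]^2$ we have $\Lambda^*=\frac12\Z^2$, and the admissible polygons are those that are symmetric in both axes. Scaling by two and keeping one quadrant, we get the following rule. The width $\omega_p$ is the least length of a concave non-increasing polygonal path, with vertices in $\Z_{\ge0}^2$, that goes from the vertical to the horizontal axis and has at least $p+1$ points of $\Z^2_{\ge0}$ on or below it. A final vertical edge is allowed. The sequence begins
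\[
1,\quad\sqrt2,\quad2,\quad1+\sqrt2,\quad2\sqrt2.
\]
The first three values are those found in \cite{CC}.
\end{example}

\begin{example}[The equilateral triangle]
For the triangle of side $1$ we have $A=\sqrt3/4$, and $\Lambda^*$ is a hexagonal lattice with shortest vectors of length $2/3$. The three smallest admissible polygons other than $\{0\}$ are regular hexagons with sides $2/3$, $2/\sqrt3$ and $4/3$. They have $N=3$, $4$ and $6$. So
\[
\omega_1=\omega_2=\frac{\sqrt3}2,\qquad\omega_3=\frac32,\qquad\omega_4=\omega_5=\sqrt3.
\]
Up to scaling, the first four values are again those of \cite{CC}.
\end{example}

\begin{example}[The regular tetrahedron]
If $M$ is the quotient of $T$ by $y\mapsto-y$, then $N(K)=(|K\cap\Lambda^*|+1)/2$, and so $\omega_p(M)=\omega_{2p}(T)/2$. For a hexagonal lattice $\Lambda$ this gives all the widths of the surface of a regular tetrahedron.
\end{example}

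\subsection{Proof of Theorem~\ref{thm:weyl}}
\label{sec:weyl}

Let $D_r$ be the disc of radius $r$ centered at the origin. The boundary term comes from the following count.

\begin{lemma}
\label{lem:count}
For admissible polygons $K$ we have
\[
N(K)=\frac{|K\cap\Lambda^*|}{|H|}+O(1+\per(K)).
\]
If $r\to\infty$ and $K/r\to D_1$ in the Hausdorff metric, then the error term is $\ell r/2+o(r)$.
\end{lemma}

\begin{proof}
The group $H$ acts on the complex trigonometric polynomials with frequencies in $K$. Since $K=-K$, the invariant ones form a space of complex dimension $N(K)$. So $N(K)$ is the average of the traces of the elements of $H$. The trace of $g(y)=Py+b$ is the sum of $e^{2\pi i\ip vb}$ over the $v\in K\cap\Lambda^*$ that are fixed by $P$. It is $|K\cap\Lambda^*|$ for the identity, and it is $1$ for a nontrivial rotation.

Suppose that $P$ is a reflection. The fixed frequencies are then the multiples of a primitive vector $v_0\in\Lambda^*$, so the trace is $O(1+\per(K))$. This proves the first claim. For the second there are two cases.
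\begin{itemize}
\item If $\ip{v_0}b\notin\Z$, then $g$ has no fixed point in $T$, and the trace is a bounded geometric sum.
\item If $\ip{v_0}b\in\Z$, then the trace is $2r/|v_0|+o(r)$. After changing $b$ by a vector of $\Lambda$ we may assume that $b\perp v_0$. The group $\Lambda\cap v_0^\perp$ is generated by a vector of length $d=\area(T)|v_0|$. The fixed set of $g$ in $T$ lifts to a family of parallel lines at spacing $d/2$, so its length is $2\area(T)/d=2/|v_0|$.
\end{itemize}
In both cases the trace is $r$ times the length of the fixed set of $g$, plus $o(r)$. A generic point of $\partial M$ has $|H|/2$ preimages in $T$, each fixed by one reflection. So these lengths add up to $|H|\ell/2$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
For the upper bound let $K$ be the convex hull of $D_r\cap\Lambda^*$. It is admissible, and $c(K)\le\pi Ar$. The classical estimate for lattice points in an ellipse \cite{Kra} says that $|D_r\cap\Lambda^*|=\pi r^2\area(T)+O(r^{2/3})$. By Lemma~\ref{lem:count},
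\[
N(K)=\pi Ar^2+\frac{\ell r}2+o(r)=\frac{(\pi Ar+\ell/4)^2}{\pi A}+o(r).
\]
Fix $\varepsilon>0$ and define $r$ by $\pi Ar=\sqrt{\pi Ap}-\ell/4+\varepsilon$. Then $N(K)\ge p+1$ for large $p$. Hence $\omega_p\le\sqrt{\pi Ap}-\ell/4+o(1)$.

For the lower bound let $K$ attain the minimum in Theorem~\ref{thm:main}, and define $r$ by $\per(K)=2\pi r$. Then $\omega_p=\pi Ar$, and $r\to\infty$ with $p$. Let $q$ be the number of primitive lattice segments in the boundary of $K$, so that $q=O(r)$. By Pick's formula,
\begin{equation}
\label{eq:pick}
|K\cap\Lambda^*|=\area(T)\area(K)+\frac q2+1.
\end{equation}
The first part of Lemma~\ref{lem:count} now gives $p\le A\area(K)+O(r)$, while the upper bound gives $p\ge\pi Ar^2-O(r)$. So the convex sets $K/r$ have perimeter $2\pi$, are centered at the origin, and have area tending to $\pi$. By Blaschke's selection theorem and the equality case of the isoperimetric inequality, $K/r\to D_1$.

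In particular, every edge of $K$ has length $o(r)$. For a fixed $C$, only finitely many lattice vectors have length at most $C$, so the edges parallel to them contribute $o(r)$ to $q$. The other edges contribute at most $2\pi r/C$. Thus $q=o(r)$. Using \eqref{eq:pick}, the inequality $\area(K)\le\pi r^2$ and the second part of Lemma~\ref{lem:count}, we get
\[
p\le N(K)\le\pi Ar^2+\frac{\ell r}2+o(r)=\frac{(\omega_p+\ell/4)^2}{\pi A}+o(\sqrt p).
\]
That is, $\omega_p\ge\sqrt{\pi Ap}-\ell/4-o(1)$.
\end{proof}

\begin{remark}
An expansion of this form does not hold for all surfaces. On the round unit sphere, by \cite{CM}, the difference $\omega_p-\sqrt{\pi Ap}$ equals $2\pi(\lfloor\sqrt p\rfloor-\sqrt p)$, which has no limit.
\end{remark}

\end{document}
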